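\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\qed}{\hfill$\square$}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}

\begin{document}
\title{Hydrodynamics for monotone growth processes\\ in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an almost sure hydrodynamic limit, with a rate, for monotone local
growth processes over $\Z^d$. The surface may move both up and down, the
Hamiltonian need not be convex or concave, and no invariant measure has to be
known. For local constraints, this settles the problem left open in dimension
$d\geq2$ by Rezakhanlou (2001). We then describe the limit shape and the
stationary states that grow out of a corner. Finally we show that an arbitrarily
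weak field gives a positive speed to every surface whose slope is not frozen.
\end{abstract}

\section{Introduction and Notation}

Rezakhanlou (2001, 2002) studied random surfaces $h:\Z^d\to\Z$ with constrained
increments, whose heights rise and fall by one unit at rates $\lambda^+$ and
$\lambda^-$. When one rate vanishes, the process obeys a microscopic Lax--Hopf
formula, which leads to a Hamilton--Jacobi equation (see also Sepp\"al\"ainen
(2000)). When both rates are positive the formula is lost. For local constraints
he still obtained the hydrodynamic limit if $d=1$. If $d\geq2$, he could only
show that limit points solve an equation whose Hamiltonian is possibly random.
We show that the limit exists and is deterministic, for the following larger
class of processes.

Let $F\subset\Z^d\setminus\{0\}$ be finite, possibly empty, and let $v:F\to\Z$.
The state space and the set of slopes are
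\[
\Gamma=\{h\in\Z^{\Z^d}:\ h(x+z)-h(x)\leq v(z)\ \ \forall x\in\Z^d,\ z\in F\},
\]
\[
K=\{p\in\R^d:\ p\cdot z\leq v(z)\ \ \forall z\in F\}.
\]
We assume $K\neq\emptyset$. The set $\Gamma$ is stable under the shifts $\tau_x$,
under addition of integers, and under $\wedge$ and $\vee$. For $p\in K$ it
contains the plane $h^p(x)=\lfloor p\cdot x\rfloor$. We write $B(x,\ell)$ for the
set of sites at Euclidean distance at most $\ell$ from $x$.

Let $(A,\lambda)$ be a finite measure space and let $\Phi_a:\Gamma\to\Gamma$,
$a\in A$, be a measurable family of maps. We suppose that, for some $r,m\geq1$:

\begin{itemize}
\item[(H1)] $\Phi_ah-h$ vanishes outside $B(0,r)$, is bounded by $m$, and depends
only on the restriction of $h$ to $B(0,r)$;
\item[(H2)] $\Phi_a(h+1)=\Phi_ah+1$;
\item[(H3)] $h\leq h'$ implies $\Phi_ah\leq\Phi_ah'$.
\end{itemize}

Consider a Poisson process on $\R_+\times\Z^d\times A$ with intensity
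$dt\otimes\lambda$ at each site. At a point $(t,x,a)$ we apply $\Phi_{x,a}$, the
translate of $\Phi_a$ to $x$. This defines a random flow
$S_{s,t}:\Gamma\to\Gamma$ and the process $h_t=S_{0,t}h_0$. The flow preserves
order and commutes with addition of integers.

For statements on stationary states, and in Section 3, we also assume:

\begin{itemize}
\item[(B)] $K$ has nonempty interior, and each point of $\Z^d$ is a sum of
elements of $F$.
\end{itemize}

\noindent Under (B), $K$ is compact and the elements of $\Gamma$ are uniformly
Lipschitz.

\smallskip
\noindent{\bf Example 1.} Suppose that $h(0)$ changes by $\pm1$ at bounded local
rates $b^\pm(h)=b^\pm(h+1)$, which vanish if the move leaves $\Gamma$. Suppose
also that
\begin{equation}\label{mono}
h\leq h',\ h(0)=h'(0)\quad\Longrightarrow\quad
b^+(h)\leq b^+(h'),\quad b^-(h)\geq b^-(h').
\end{equation}
Let $\Phi_{(\pm,u)}$ perform the move when $u<b^\pm(h)$, with $u$ distributed
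according to Lebesgue measure on a bounded interval. Then (H1)--(H3) hold.
Rezakhanlou's model is the case
$b^\pm(h)=\lambda^\pm1_{\{h\pm\delta_0\in\Gamma\}}$.

\smallskip
\noindent{\bf Example 2.} In Rezakhanlou's model take $v(e_i)=0$ for $i\leq d$
and $v(-e_1-\dots-e_d)=1$. Then $h$ describes a decreasing subset $\sigma$ of
$\Z^{d+1}$, through
\[
h(x)=\max\{k:(x,0)+k(1,\dots,1)\in\sigma\}.
\]
Unit cubes are deposited at rate $\lambda^+$ and evaporate at rate $\lambda^-$.
For $d=2$ this is the biased Glauber dynamics of lozenge tilings.

\smallskip
\noindent{\bf Example 3.} Let $d=1$ and $\eta(x)=h(x-1)-h(x)\in\{0,1\}$. In the
totally asymmetric $k$-step exclusion process, a ring at $0$ raises $h(j)$,
$0\leq j<k$, exactly when
\[
h(-1)=h(j)+j+1\quad\hbox{and}\quad h(k)>h(j)-(k-j).
\]
Both conditions persist if $h$ is increased within $\Gamma$ with $h(j)$ fixed.
Hence (H3) holds.

\smallskip
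Our starting point is the treatment of Example 3 by Guiol, Ravishankar \& Saada
(1999), which built on Andjel \& Vares (1987). Their flux has an inflection
point, so the Lax--Hopf formula is unavailable, and they rely on monotonicity
instead. They compare the process with simpler initial profiles and write a
balance law along a ray. They then observe that a mixture of equilibria which
attains the maximum in this law must be concentrated on the maximizer.
Bahadoran, Guiol, Ravishankar \& Saada (2002, 2006, 2010) extended the method to
general attractive systems on $\Z$. We follow the same plan for surfaces. When
$d\geq2$ there is no ordered family of equilibria to compare with, so we compare
with planes. The first task is to show that a plane remains a plane.

To our knowledge, the earlier results for $d\geq2$ without a Lax--Hopf formula
concern special models with explicit stationary measures: see Zhang (2018),
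Legras \& Toninelli (2019), Lerouvillois (2020), Lerouvillois \& Toninelli
(2022), and the survey of Toninelli (2018). Three of our tools come from
elsewhere.
\begin{itemize}
\item Concentration was combined with approximate additivity by Armstrong \&
Cardaliaguet (2018) in homogenization, and by Garnier \& Ziliotto (2023) for
oriented games. The latter argument is the closest to our proof of Theorem
\ref{planes}.
\item The doubling of variables in the proof of Theorem \ref{cauchy} follows
Crandall \& Lions (1984).
\item Comparison with an equilibrium under a ceiling was used for biased plane
partitions by Caputo, Martinelli \& Toninelli (2011).
\end{itemize}

Section 2 contains the hydrodynamic limit and the Riemann case. In Section 3 we
determine the sign of the speed of a surface driven by a field.

\section{The hydrodynamic equation}

\subsection{Heuristic derivation of the equation}

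We have $\frac d{dt}\E h_t(x)=\E j(\tau_xh_t)$, where
\[
j(h)=\sum_{y\in\Z^d}\int_A(\Phi_{y,a}h-h)(0)\,\lambda(da)
\]
is a bounded local function of the increments of $h$. Suppose that each slope
$p$ carried a unique stationary state $\mu_p$, and that local equilibrium held.
Under Euler scaling the height would then solve
\begin{equation}\label{HJ}
\partial_tu=H(Du),\qquad u(0,\cdot)=u_0,
\end{equation}
with $H(p)=\mu_p(j)$. Neither supposition is available. We therefore define $H$
as the speed of the surface started from $h^p$, and return to stationary states
afterwards.

\subsection{Hydrodynamics for planar and general profiles}

\subsubsection{Notation and results}

Put $e(t)=\sqrt t\,(\log t)^2$.

\begin{theorem}\label{planes}
Assume (H1)--(H3). There is a bounded Lipschitz function $H:K\to\R$ such that,
for all $p\in K$, $t\geq2$ and $k\geq1$,
\begin{equation}\label{mean}
|\E S_{0,t}h^p(0)-tH(p)|\leq Ce(t),
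\end{equation}
\begin{equation}\label{tail}
\P\big(|S_{0,t}h^p(0)-tH(p)|>Ce(t)\big)\leq C_kt^{-k}.
\end{equation}
The constants depend only on $d,r,m$, on an upper bound for $\lambda(A)$, and,
for $C_k$, on $k$.
\end{theorem}

We extend $H$ to $\R^d$ by composing it with the projection on $K$. A continuous
function $u$ is a {\sl viscosity solution} of (\ref{HJ}) if $u(0,\cdot)=u_0$ and
the following holds for every $C^1$ function $\varphi$: at each local minimum of
$u-\varphi$ with $t>0$ we have $\partial_t\varphi\geq H(D\varphi)$, and at each
such local maximum we have the reverse inequality. We use two classical facts,
valid for any Lipschitz $H$.

\smallskip
1. (Crandall \& Lions (1983), Ishii (1984)) If $u_0$ is Lipschitz, there is a
unique Lipschitz viscosity solution. Ordered initial data give ordered solutions.

2. (Hopf's formula; Bardi \& Evans (1984)) If $u_0$ is also convex, with Legendre
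transform $u_0^*$, then $u(t,x)=\sup_p\{p\cdot x-u_0^*(p)+tH(p)\}$.

\smallskip
Call $u_0$ {\sl $\Lambda$-admissible} if it is $\Lambda$-Lipschitz and
$u_0(x+sz)-u_0(x)\leq sv(z)$ for all $x\in\R^d$, $s>0$, $z\in F$. By fact 1,
applied to translates of $u$, each $u(t,\cdot)$ is then $\Lambda$-admissible, and
$|\partial_tu|\leq\|H\|_\infty$. It follows that at a local extremum of
$u-\varphi$,
\begin{equation}\label{inK}
D\varphi\in K,\qquad |D\varphi|\leq\Lambda .
\end{equation}
In particular the choice of the extension of $H$ plays no role.

\begin{theorem}\label{cauchy}
Assume (H1)--(H3). There are constants $V$ and $C=C(\Lambda,R,T)$ such that, for
all $\Lambda,R,T>0$ and $N\geq2$, the following holds with probability at least
$1-CN^{-2}$. For every $h_0\in\Gamma$ and every $\Lambda$-admissible $u_0$, the
viscosity solution $u$ of (\ref{HJ}) satisfies
\begin{align*}
\sup_{t\leq T,\ x\in B(0,NR)}\Big|\frac{h_{Nt}(x)}N-u\Big(t,\frac xN\Big)\Big|
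\leq{}&\sup_{x\in B(0,N(R+VT))}\Big|\frac{h_0(x)}N-u_0\Big(\frac xN\Big)\Big|\\
&+C\,\frac{\log N}{N^{1/4}} .
\end{align*}
Consequently, almost surely, whenever $h_0^N\in\Gamma$ and
$N^{-1}h_0^N(\lfloor Nx\rfloor)$ converges locally uniformly to a Lipschitz
function $u_0(x)$, we have
\[
\lim_{N\to\infty}N^{-1}h^N_{Nt}(\lfloor Nx\rfloor)=u(t,x)
\]
locally uniformly in $(t,x)$.
\end{theorem}

\begin{remark}\rm
The exponent $1/2$ in (\ref{tail}) cannot be lowered in this generality, since
independent Poisson columns satisfy (H1)--(H3). We make no such claim for the
exponent $1/4$.
\end{remark}

\subsubsection{Proof of Theorem \ref{planes}}

We begin with finite propagation.

\begin{lemma}\label{prop}
There is $V\geq1$ such that, for $x\in\Z^d$, $s\geq0$ and $\ell\geq1$, there is an
event ${\cal C}(x,s,\ell)$ of probability at least $1-e^{-\ell}$ on which the
following holds for all $t\in[s,s+\ell]$ and $h,h'\in\Gamma$.

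(a) $S_{s,t}h(x)$ depends only on the restriction of $h$ to $B(x,V\ell)$. It is
unchanged if Poisson points outside this ball are erased.

(b) If $b\in\R$ and $h\leq h'+b$ on $B(x,V\ell)$, then
$S_{s,t}h(x)\leq S_{s,t}h'(x)+b$.

(c) $|S_{s,t}h(x)-h(x)|\leq C\ell$.
\end{lemma}

\noindent{\bf Proof:} A {\sl chain} is a sequence of Poisson points with times
$s+\ell\geq t_1>\dots>t_n>s$ and sites satisfying $|x_1-x|\leq r$ and
$|x_{i+1}-x_i|\leq2r$. The expected number of chains of length $n$ is at most
$(C_0\ell)^n/n!$, where we may take $C_0\geq1$. For
$n=\lceil e^2C_0\ell\rceil$ this is at most $e^{-\ell}$. Let ${\cal C}(x,s,\ell)$
be the event that there is no chain of this length.

Tracing dependencies backward in time gives (a). For (b), note that
$h\wedge(h'+\lfloor b\rfloor)$ belongs to $\Gamma$ and agrees with $h$ on the
ball, then use (a), (H2) and (H3). The points that can modify $h(x)$ form a
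chain, which gives (c).\qed

\smallskip
Below, a probability is {\sl negligible} if it is at most $C_kt^{-k}$ for every
$k$, uniformly in the initial configuration. We often use that $|h_t(x)-h_0(x)|$
is at most $m$ times a Poisson variable of mean $Ct$. By the Cauchy--Schwarz
inequality, negligible events thus contribute $O(1)$ to the expectations below.

\smallskip
\noindent{\it First step: concentration.}\par
We claim that, for every $h_0\in\Gamma$,
\begin{equation}\label{conc}
\P\big(|h_t(x)-\E h_t(x)|>e(t)\big)\quad\hbox{is negligible}.
\end{equation}
Take $x=0$. Erase the Poisson points outside $B(0,Vt)$, and cut $[0,t]$ into
$\lceil t\rceil$ intervals of length at most one. If some site of the ball has
more than $\log t$ points in one of these intervals, erase all the points of that
interval. Let $Z$ be the height at $(t,0)$ produced by the remaining points.

A Poisson variable of bounded mean exceeds $\log t$ with probability at most
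$(C/\log t)^{\log t}$. Together with Lemma \ref{prop}(a), this shows that
$Z\neq h_t(0)$ has negligible probability. Hence $|\E Z-\E h_t(0)|\leq C$.

The variable $Z$ is a function of $\lceil t\rceil$ independent blocks of points.
After erasure, one block moves each height by at most $C\log t$. By (H2) and
(H3), later updates do not increase the uniform distance between two surfaces.
So replacing one block changes $Z$ by at most $C\log t$. McDiarmid's (1989)
inequality states that a function of $n$ independent variables with differences
bounded by $b$ deviates from its mean by more than $y$ with probability at most
$2\exp(-2y^2/nb^2)$. Thus
\[
\P\big(|Z-\E Z|>e(t)/2\big)\leq2\exp(-c(\log t)^2),
\]
and (\ref{conc}) follows.

\smallskip
\noindent{\it Second step: comparison with two planes.}\par
Start from $h_0=h^p$ and put $a(t)=\E h_t(0)$. For every $y$,
\begin{equation}\label{floor}
h^p\leq h^p(y+\cdot)-h^p(y)\leq h^p+1 .
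\end{equation}
By monotonicity and translation invariance, $|\E h_t(y)-h^p(y)-a(t)|\leq1$. By
(\ref{conc}), outside an event of negligible probability,
\[
|h_t(y)-h^p(y)-a(t)|\leq e(t)+1\qquad\hbox{for all }y\in B(0,Vt).
\]
Let $s\leq t$. If ${\cal C}(0,t,t)$ also occurs, Lemma \ref{prop}(b), used in both
directions, gives
\[
|h_{t+s}(0)-a(t)-S_{t,t+s}h^p(0)|\leq e(t)+1 .
\]
Taking expectations,
\begin{equation}\label{add}
|a(t+s)-a(t)-a(s)|\leq Ce(t),\qquad 0\leq s\leq t,\quad t\geq2 .
\end{equation}

\smallskip
\noindent{\it Third step: conclusion.}\par
For $t\geq2$ we have $\sum_{n\geq0}2^{-n}e(2^nt)\leq Ce(t)$. By (\ref{add}) with
$s=t$, the limit $\bar a(t)=\lim_n2^{-n}a(2^nt)$ exists for all $t>0$, and
$|\bar a(t)-a(t)|\leq Ce(t)$ for $t\geq2$. By (\ref{add}) again, $\bar a$ is
additive. Since $|\bar a(t)|\leq Ct$, it is linear, and we write
$\bar a(t)=tH(p)$. This gives (\ref{mean}), and (\ref{tail}) follows from
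(\ref{conc}).

Finally, $|h^p-h^q|\leq Vt|p-q|+1$ on $B(0,Vt)$. Lemma \ref{prop}(b) and
(\ref{tail}) yield $|H(p)-H(q)|\leq V|p-q|$.\qed

\subsubsection{Proof of Theorem \ref{cauchy}}

We may suppose that $N$ is large. We work in microscopic units, with
$U(s,y)=Nu(s/N,y/N)$, which solves the same equation and has the same Lipschitz
constants as $u$. Set
\[
\ell=N^{1/2}(\log N)^2,\qquad \kappa=N^{3/4}\log N,\qquad
n_0=\lfloor NT/\ell\rfloor,
\]
\[
B_n=B\big(0,NR+(n_0-n)V\ell\big),\qquad 0\leq n\leq n_0 .
\]

\noindent{\it First step: the good event.}\par
Choose a $1/\ell$-net of $K\cap\{|p|\leq\Lambda\}$ with at most $C\ell^d$ points.
Let ${\cal G}$ be the event that, for all $n\leq n_0$, $x\in B_0$ and $p$ in the
net, ${\cal C}(x,n\ell,\ell)$ occurs and
\[
\big|S_{n\ell,(n+1)\ell}[h^p(\cdot-x)](x)-\ell H(p)\big|\leq Ce(\ell).
\]
The number of these conditions is polynomial in $N$. By (\ref{tail}),
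$\P({\cal G})\geq1-CN^{-2}$. The event ${\cal G}$ involves neither $h_0$ nor
$u_0$, and the rest of the argument is deterministic.

On ${\cal G}$, Lemma \ref{prop}(b) gives the following for $n\leq n_0$,
$x\in B_0$, $h\in\Gamma$, $b\in\R$, and any $p\in K$ with $|p|\leq\Lambda$:
\begin{equation}\label{step}
\begin{array}{c}
h(x')\leq b+p\cdot(x'-x)\ \hbox{ for all }x'\in B(x,V\ell)\\[3pt]
\Longrightarrow\quad S_{n\ell,(n+1)\ell}h(x)\leq b+\ell H(p)+Ce(\ell).
\end{array}
\end{equation}
Indeed, replacing $p$ by the nearest point of the net costs $O(1)$. The
corresponding lower bound holds too.

\smallskip
\noindent{\it Second step: doubling of variables.}\par
Let $\delta=C_1N^{-1/4}\log N$, where $C_1$ is chosen below. For $0\leq n\leq n_0$,
$x\in B_n$, $s\geq0$ and $y\in\R^d$, define
\[
\Psi(n,x,s,y)=h_{n\ell}(x)-U(s,y)-\frac{|x-y|^2+(n\ell-s)^2}{2\kappa}
-\delta n\ell .
\]
Since $U$ is Lipschitz, $\Psi$ attains its maximum at some $(n,x,s,y)$, and there
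$|x-y|+|n\ell-s|\leq C\kappa$.

Suppose that $n\geq1$ and $s>0$. Put $p=(x-y)/\kappa$ and $q=(n\ell-s)/\kappa$.
Maximality in the variables $(s,y)$ provides a test function touching $U$ from
below, with gradient $p$ and time derivative $q$. Thus $q\geq H(p)$, and by
(\ref{inK}), $p\in K$ and $|p|\leq\Lambda$.

Every $x'\in B(x,V\ell)$ belongs to $B_{n-1}$. The inequality
$\Psi(n-1,x',s,y)\leq\Psi(n,x,s,y)$ reads
\[
h_{(n-1)\ell}(x')\leq h_{n\ell}(x)+p\cdot(x'-x)-(q+\delta)\ell
+\frac{|x'-x|^2+\ell^2}{2\kappa}.
\]
Applying (\ref{step}) to $h_{(n-1)\ell}$ and dividing by $\ell$, we obtain
\[
\delta\leq H(p)-q+C\frac\ell\kappa+C\frac{e(\ell)}\ell\leq CN^{-1/4}\log N .
\]
The last constant does not depend on $C_1$, so this is false for $C_1$ large
enough.

\smallskip
\noindent{\it Third step: conclusion.}\par
Hence $n=0$ or $s=0$ at the maximum. In both cases
$n\ell+s+|x-y|\leq C\kappa$. By Lemma \ref{prop}(c),
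$h_{n\ell}(x)\leq h_0(x)+C\kappa$. Therefore
\[
\max\Psi\leq\Delta+C\kappa,\qquad\hbox{where }\
\Delta=\max_{B_0}|h_0-U(0,\cdot)|.
\]
Evaluating $\Psi$ at $(n,x,n\ell,x)$, for any $n\leq n_0$ and $x\in B(0,NR)$, we get
\[
h_{n\ell}(x)-U(n\ell,x)\leq\Delta+C\kappa+\delta NT\leq\Delta+CN^{3/4}\log N .
\]
The opposite bound is obtained in the same way, with $U-h$ in place of $h-U$. By
Lemma \ref{prop}(c), passing to intermediate times costs $C\ell$. This proves the
estimate.

A Lipschitz limit of rescaled elements of $\Gamma$ is admissible. The last
assertion thus follows from the Borel--Cantelli lemma, applied to integer values
of $\Lambda,R,T$.\qed

\subsection{Hydrodynamics in the Riemann case}

Under (B), the increments of $h_t$ form a Feller process on the compact space
${\bf X}=\Gamma/\Z$. We denote by ${\cal I}$ its invariant measures and by
${\cal S}$ the translation invariant measures on ${\bf X}$. We write
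$\nabla h=(h(e_i)-h(0))_{i\leq d}$.

\begin{lemma}\label{slope}
Assume (B) and let $\mu\in{\cal I}\cap{\cal S}$. Then $\mu$-almost every $h$ has a
slope $p(h)\in K$, in the sense that $h(x)-h(0)=p(h)\cdot x+o(|x|)$. If $\gamma$ is
the law of the slope, then
\[
\mu(\nabla h)=\int p\,\gamma(dp),\qquad \mu(j)=\int H(p)\,\gamma(dp).
\]
\end{lemma}

\noindent{\bf Proof:} Normalize $h(0)=0$. By the ergodic theorem, $h(nx)/n$
converges almost surely and in $L^1$ for each $x\in\Z^d$. Since $h$ is Lipschitz,
the limit is a shift invariant function of $h$. By stationarity it is therefore
additive in $x$. The Lipschitz bound makes the convergence uniform over
directions. This gives the slope and the first formula.

Start the process from $\mu$. The solution of (\ref{HJ}) with datum $p\cdot x$ is
$p\cdot x+tH(p)$. By Theorem \ref{cauchy}, $h_N(0)/N\to H(p(h_0))$ almost surely,
and also in $L^1$ by the Poisson bound. Since $\E h_N(0)=N\mu(j)$, the second
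formula follows.\qed

\begin{theorem}\label{riemann}
Let $K_0\subset K$ be compact and convex, and let
$h_0(x)=\lfloor\max_{p\in K_0}p\cdot x\rfloor$.

(i) Almost surely, locally uniformly in $w\in\R^d$,
\[
\lim_{t\to\infty}\frac{h_t(\lfloor tw\rfloor)}t=f(w):=
\max_{p\in K_0}\,[\,p\cdot w+H(p)\,].
\]

(ii) Assume (B) and $K_0=K$. Let $L=L(T)$ be integers with $L\to\infty$ and
$L/T\to0$. Let $\zeta$ be uniform on $[0,L]^d$ and independent of the process,
and put $Y_t=\lfloor tw+\zeta\rfloor$. Then every limit point $\mu$ of
\[
\mu_T=\frac1T\int_0^T{\rm Law}(\tau_{Y_t}h_t)\,dt,\qquad T\to\infty,
\]
belongs to ${\cal I}\cap{\cal S}$. Under $\mu$, the slope is almost surely a
maximizer of $p\mapsto p\cdot w+H(p)$ on $K$.
\end{theorem}

\noindent{\bf Proof:} The surface $h_0$ is a supremum of planes, so it lies in
$\Gamma$. Part (i) is Theorem \ref{cauchy} combined with Hopf's formula.

For (ii) we use the argument of Guiol, Ravishankar \& Saada (1999). A unit shift
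changes the law of $Y_t$ by $O(1/L)$ in total variation, so $\mu\in{\cal S}$. In
one dimension, for any function $g$ on $\Z$ and almost every $a$,
\[
\frac d{da}\E g(\lfloor a+\zeta\rfloor)
=\frac{g(\lfloor a\rfloor+L)-g(\lfloor a\rfloor)}L .
\]
We apply this coordinate by coordinate. If $g$ is bounded on $\Z^d$, then
$\frac d{dt}\E g(Y_t)=O(1/L)$. If $g$ is Lipschitz, then
\[
\frac d{dt}\E g(Y_t)=\sum_iw_i\,\E[g(Y_t+e_i)-g(Y_t)]+O(1/L).
\]

Let ${\cal L}$ be the generator and $\phi$ a local function on ${\bf X}$.
Integrating the derivative of $\E\phi(\tau_{Y_t}h_t)$ over $[0,T]$ gives
$\mu_T({\cal L}\phi)=O(1/T+1/L)$. So $\mu({\cal L}\phi)=0$ for all local $\phi$,
which means that $\mu\in{\cal I}$ (Liggett (1985), Chapter I).

The same computation for the height itself is the balance law along the ray:
\[
\frac1T\,\E[h_T(Y_T)-h_0(Y_0)]=\mu_T(j+w\cdot\nabla h)+O(1/L).
\]
The left side tends to $f(w)$, by (i), the Poisson bound, and $L=o(T)$. Lemma
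\ref{slope} then gives
\[
\int_K[H(p)+w\cdot p]\,\gamma(dp)=\max_{p\in K}\,[H(p)+w\cdot p].
\]
Hence $\gamma$ is carried by the maximizers.\qed

\begin{remark}\rm
In Example 3 the Bernoulli measures are invariant, so Lemma \ref{slope} gives
$H(-\alpha)=G_k(\alpha)=\sum_{i=1}^ki\alpha^i(1-\alpha)$. Thus $H$ is in general
neither convex nor concave. When $K_0$ is a segment, (i) reduces to the
maximization of $G_k(\alpha)-w\alpha$ over an interval of densities, as in
Guiol, Ravishankar \& Saada (1999).
\end{remark}

\section{Asymptotic speed of a driven surface}

Theorem \ref{planes} leaves open the possibility that $H$ vanishes. This is a real
concern under a weak field, since a rigid surface can advance only by nucleating
new layers. The error bound in (\ref{tail}) allows us to rule it out.

We assume (B) and consider Example 1, with $b^\pm(h)>0$ whenever
$h\pm\delta_0\in\Gamma$. There are finitely many local patterns, so the nonzero
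rates are bounded below. We say that the dynamics is {\sl driven by the field}
$\beta\in\R$ if, for some local function $W$ on ${\bf X}$, the rates satisfy
detailed balance with respect to the formal weight
\begin{equation}\label{gibbs}
\exp\Big(\beta\sum_xh(x)-\sum_xW(\tau_xh)\Big).
\end{equation}
Rezakhanlou's model corresponds to $W=0$ and $e^\beta=\lambda^+/\lambda^-$.

\begin{theorem}\label{sign}
For a dynamics driven by the field $\beta$, $H$ vanishes on $\partial K$. In the
interior of $K$, $H$ is positive if $\beta>0$, negative if $\beta<0$, and zero if
$\beta=0$.
\end{theorem}

\noindent{\bf Proof:} If $p\cdot z=v(z)$ for some $z\in F$, then
$h^p(x+z)-h^p(x)=v(z)$ for all $x$. No move is possible, so $H(p)=0$.

Now let $\beta>0$, and let $p$ be at distance $\theta>0$ from the complement of
$K$. Write $P=h^p$ and $M=4/\theta$. The constants $c,C$ may depend on $p$ and on
the dynamics. The integer $R$ will be large.

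\smallskip
\noindent{\it First step: volume against surface.}\par
Let $\bar v(x)$ be the minimum of $\sum_iv(z_i)$ over all ways of writing
$x=\sum_iz_i$ with $z_i\in F$. It is subadditive, and
$\bar v(x)\geq p\cdot x+\theta|x|$. Every $h\in\Gamma$ satisfies
$h(x)-h(y)\leq\bar v(x-y)$. The {\sl tent} $g_y(x)=P(y)-\bar v(y-x)$ thus belongs
to $\Gamma$, and
\begin{equation}\label{tent}
g_y(y)=P(y),\qquad g_y\leq P,\qquad g_y(x)\leq P(x)+1-\theta|x-y| .
\end{equation}

Let $\Omega\subset\Gamma$ be a set of surfaces that coincide outside a ball of
radius $ML$, and let $\pi$ be the probability on $\Omega$ with weights
(\ref{gibbs}). Then $|\Omega|\leq e^{CL^d}$, and the sum of the $W$ terms varies by
at most $CL^d$ over $\Omega$. Suppose that $g\geq h$ are in $\Omega$ and
$\max(g-h)\geq L$. Since $g-h$ is Lipschitz, $\sum_x(g-h)(x)\geq cL^{d+1}$, so that
$\pi(h)\leq e^{CL^d-c\beta L^{d+1}}$. Summing over $h$, for large $L$,
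\begin{equation}\label{vol}
\pi\big\{h:\ \exists g\in\Omega,\ g\geq h,\ \max(g-h)\geq L\big\}
\leq e^{-cL^{d+1}} .
\end{equation}

\smallskip
\noindent{\it Second step: equilibrium under a ceiling.}\par
For a finite set $D$, let $\pi_D$ be the probability with weights (\ref{gibbs}) on
the finite set $\{h\in\Gamma:h\leq P,\ h=P\hbox{ off }D\}$. We claim that,
uniformly in $D$ and $y_0$,
\begin{equation}\label{dip}
\pi_D\{h(y_0)\leq P(y_0)-R\}\leq e^{-cR^{d+1}} .
\end{equation}
Let $E(y,L)$ be the event that $(P-h)(y)\geq L$ and $P-h\leq2L$ on $B(y,2ML)$. On
this event, define $g=h\vee g_y$ on $B(y,ML)$ and $g=h$ elsewhere. By
(\ref{tent}), $g_y\leq h$ on $B(y,2ML)\setminus B(y,ML)$. For large $L$, each
constraint involves either two sites of $B(y,2ML)$ or two sites outside
$B(y,ML)$. Hence $g\in\Gamma$. Moreover $h\leq g\leq P$ and $g(y)\geq h(y)+L$.
Conditioning on $h$ outside $B(y,ML)$ and applying (\ref{vol}), we get
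$\pi_D(E(y,L))\leq e^{-cL^{d+1}}$.

Suppose now that $(P-h)(y_0)\geq R$, and let $L_i=2^iR$. If $E(y_i,L_i)$ fails,
choose $y_{i+1}\in B(y_i,2ML_i)$ with $(P-h)(y_{i+1})>L_{i+1}$. This procedure
stops because $P-h$ is bounded. So $E(y,L_i)$ occurs for some $i$ and some
$y\in B(y_0,2ML_i)$. Summing over $i$ and $y$ proves (\ref{dip}).

\smallskip
\noindent{\it Third step: the surface does not retreat.}\par
Let $T=\exp(C_2R^d)$, with $C_2$ fixed in the next step. Put $Q=B(0,MR)$ and
$Q^+=B(0,MR+r)$, and start from $h_0=P$. We claim that
\begin{equation}\label{stay}
\P\big(h_t\geq P-R\hbox{ on }Q^+\hbox{ for all }t\leq T\big)\geq1-e^{-cR^{d+1}} .
\end{equation}
Let $D=B(0,MR+r+VT)$. By Lemma \ref{prop}(a), up to an event of probability
$|Q^+|e^{-T}$, we may erase the Poisson points outside $D$. By monotonicity, the
surface is then only lowered if we suppress the moves that go above $P$, and
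start from $\pi_D$ instead of $P$. The resulting chain is stationary.

The expected number of entrances of this chain into $\{h(y)\leq P(y)-R\}$ before
time $T$ equals the expected number of exits. By (\ref{dip}), this number is at
most $CTe^{-cR^{d+1}}$. We add the probability of starting in that set and sum
over $y\in Q^+$. Since $\log T=O(R^d)$, (\ref{stay}) follows.

\smallskip
\noindent{\it Fourth step: the surface advances.}\par
Let $\Omega=\{h\in\Gamma:h=P-R\hbox{ off }Q\}$, with Gibbs measure $\pi$ and
maximal element $\hat h$. Let $h^Q_t$ be the chain on $\Omega$ that starts from
$P-R$ and uses the Poisson points in $Q$. On the event in (\ref{stay}), induction
on these points and (\ref{mono}) give $h_t\geq h^Q_t$ on $Q$ for $t\leq T$.

By (\ref{tent}), $(P-R)\vee(g_0+2R)\in\Omega$, so $\hat h(0)\geq2R$. Then
(\ref{vol}) gives
\begin{equation}\label{high}
\pi\{h(0)\leq R\}\leq e^{-cR^{d+1}} .
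\end{equation}

We next bound the relaxation time of $h^Q$. Any $h\in\Omega\setminus\{\hat h\}$
can be raised at a site where $h<\hat h$. To see this, choose among such sites
one, $y$, that minimizes $h(y)-p\cdot y$. If the move at $y$ were forbidden, we
would have $h(y)=h(y-z)+v(z)$ for some $z\in F$. Since $v(z)>p\cdot z$, minimality
would force $h(y-z)=\hat h(y-z)$. But then
$\hat h(y)\leq\hat h(y-z)+v(z)=h(y)$, a contradiction.

Thus each $h\in\Omega$ is joined to $\hat h$ by an increasing path of at most
$CR^{d+1}$ moves. As $\beta>0$, every $h'$ on this path satisfies
$\pi(h)\leq e^{CR^d}\pi(h')$. We apply the Cauchy--Schwarz inequality along each
path and use $|\Omega|\leq e^{CR^d}$. For every function $\phi$ on $\Omega$, this
gives
\[
{\rm Var}_\pi(\phi)\leq\sum_h\pi(h)\big(\phi(h)-\phi(\hat h)\big)^2
\leq e^{C_3R^d}\,{\cal E}(\phi),
\]
where ${\cal E}$ is the Dirichlet form of the reversible chain $h^Q$. Also
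$\min\pi\geq e^{-CR^{d+1}}$. The total variation distance between the law of
$h^Q_T$ and $\pi$ is therefore at most
\[
(\min\pi)^{-1/2}\exp(-Te^{-C_3R^d})\leq\exp\big(CR^{d+1}-Te^{-C_3R^d}\big).
\]
Take $C_2=C_3+1$. Together with (\ref{stay}) and (\ref{high}), we obtain
\begin{equation}\label{gain}
\P\big(S_{0,T}h^p(0)<R\big)\leq e^{-cR^{d+1}} .
\end{equation}

\smallskip
\noindent{\it Fifth step: conclusion.}\par
Let $n=\lceil T^3\rceil$. Consider the event that, for all $i<n$ and
$x\in B(0,nVT)$, ${\cal C}(x,iT,T)$ occurs and
$S_{iT,(i+1)T}[h^p(\cdot-x)](x)\geq R$. This involves $e^{O(R^d)}$ conditions. By
(\ref{gain}), its probability tends to one as $R\to\infty$.

On this event, Lemma \ref{prop}(b) and (\ref{floor}) show by induction that
$h_{iT}\geq P+iR$ on $B(0,(n-i)VT)$. In particular $h_{nT}(0)\geq nR$. Comparing
with (\ref{tail}), for large $R$,
\[
nTH(p)\geq nR-Ce(nT).
\]
Since $e(nT)=O(T^2(\log T)^2)=o(n)$, we conclude that $H(p)>0$.

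The case $\beta<0$ follows by the symmetry $h\mapsto-h$. If $\beta=0$, multiply
$b^+$ by $e^\varepsilon$. This produces a dynamics driven by the field
$\varepsilon$, with speed $H_\varepsilon$. For fixed $t$, the expectation in
(\ref{mean}) is continuous in $\varepsilon$, and the constant there is uniform for
$|\varepsilon|\leq1$. So $H_\varepsilon(p)$ is continuous in $\varepsilon$. It has
the sign of $\varepsilon$ for $\varepsilon\neq0$, hence $H_0(p)=0$.\qed

\begin{corollary}
Consider Example 2, with any $d\geq1$ and $\lambda^+>\lambda^->0$.

(i) Started from the complement of the positive orthant, the surface has the
deterministic limit shape $f$ of Theorem \ref{riemann}, with $K_0=K$, and
$f(0)>0$.

(ii) There is a translation invariant stationary state with a deterministic slope
in the interior of $K$ and a positive growth speed.

\noindent Part (ii) holds for every dynamics driven by a positive field.
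\end{corollary}

\noindent{\bf Proof:} In Example 2, $K$ is the simplex with vertices
$0,-e_1,\dots,-e_d$. The initial height is
$\max(0,-x_1,\dots,-x_d)=\max_{p\in K}p\cdot x$. So Theorem \ref{riemann}(i)
applies, and $f(0)=\max H>0$ by Theorem \ref{sign}.

For $w$ near $0$, all the maximizers of $p\cdot w+H(p)$ lie in the interior of $K$,
again by Theorem \ref{sign}. They are subgradients of the convex function $f$, so
the maximizer is unique for almost every $w$. For such a $w$, Theorem
\ref{riemann}(ii) and Lemma \ref{slope} give the required state.\qed

\section{Generalizations}

\noindent 1. Theorems \ref{planes} and \ref{cauchy} do not require (B). With
$F=\emptyset$ they cover the Metropolis dynamics, with steps $\pm1$, of the
solid-on-solid and discrete Gaussian surfaces in an external field. Indeed,
convexity of the interaction gives (\ref{mono}).

\bigskip
\noindent 2. They also cover the pushing particles of Guiol, Ravishankar \& Saada
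(1999). Let $h(i)$ be the position of the $i$-th particle, so that
$K=[1,\infty)$. A ring at label $0$ advances particle $i$, $0\leq i<k$, exactly
when $h(i)=h(0)+i$ and $h(k)>h(0)+k$. This rule satisfies (H1)--(H3). Theorem
\ref{cauchy} is then a strong law for all the particles at once, from any
Lipschitz profile of positions.

\bigskip
\noindent 3. Some questions are not settled here. We do not prove that every slope
carries a stationary state, or that such a state is unique. We do not treat
constraints of infinite range. Independence in time is used in (\ref{conc}), so
static disorder is not covered either. The counterexample of Ziliotto (2017) to
homogenization of nonconvex Hamilton--Jacobi equations suggests that ergodicity
of the disorder would not be enough when $d\geq2$.

\section*{References}
\begingroup
\small\parindent=0pt\parskip=3pt

Andjel, E. D. \& Vares, M. E. (1987). Hydrodynamic equations for attractive
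particle systems on $\Z$. {\it J. Stat. Phys.} {\bf 47}.

Armstrong, S. \& Cardaliaguet, P. (2018). Stochastic homogenization of
quasilinear Hamilton--Jacobi equations and geometric motions. {\it J. Eur. Math.
Soc.} {\bf 20}.

Bahadoran, C., Guiol, H., Ravishankar, K. \& Saada, E. (2002). A constructive
approach to Euler hydrodynamics for attractive processes. Application to $k$-step
exclusion. {\it Stochastic Process. Appl.} {\bf 99}.

Bahadoran, C., Guiol, H., Ravishankar, K. \& Saada, E. (2006). Euler
hydrodynamics of one-dimensional attractive particle systems. {\it Ann. Probab.}
{\bf 34}.

Bahadoran, C., Guiol, H., Ravishankar, K. \& Saada, E. (2010). Strong
hydrodynamic limit for attractive particle systems on $\Z$. {\it Electron. J.
Probab.} {\bf 15}.

Bardi, M. \& Evans, L. C. (1984). On Hopf's formulas for solutions of
Hamilton--Jacobi equations. {\it Nonlinear Anal.} {\bf 8}.

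Caputo, P., Martinelli, F. \& Toninelli, F. L. (2011). Convergence to equilibrium
of biased plane partitions. {\it Random Structures Algorithms} {\bf 39}.

Crandall, M. G. \& Lions, P.-L. (1983). Viscosity solutions of Hamilton--Jacobi
equations. {\it Trans. Amer. Math. Soc.} {\bf 277}.

Crandall, M. G. \& Lions, P.-L. (1984). Two approximations of solutions of
Hamilton--Jacobi equations. {\it Math. Comp.} {\bf 43}.

Garnier, G. \& Ziliotto, B. (2023). Percolation games. {\it Math. Oper. Res.}
{\bf 48}.

Guiol, H., Ravishankar, K. \& Saada, E. (1999). Hydrodynamics for totally
asymmetric $k$-step exclusion processes. arXiv preprint.

Ishii, H. (1984). Uniqueness of unbounded viscosity solution of Hamilton--Jacobi
equations. {\it Indiana Univ. Math. J.} {\bf 33}.

Legras, M. \& Toninelli, F. L. (2019). Hydrodynamic limit and viscosity solutions
for a two-dimensional growth process in the anisotropic KPZ class. {\it Comm.
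Pure Appl. Math.} {\bf 72}.

Lerouvillois, V. (2020). Hydrodynamic limit of a $(2+1)$-dimensional crystal
growth model in the anisotropic KPZ class. {\it Electron. J. Probab.} {\bf 25}.

Lerouvillois, V. \& Toninelli, F. L. (2022). Hydrodynamic limit for a 2D
interlaced particle process. {\it Ann. Appl. Probab.} {\bf 32}.

Liggett, T. M. (1985). {\it Interacting Particle Systems.} Springer.

McDiarmid, C. (1989). On the method of bounded differences. In {\it Surveys in
Combinatorics}, Cambridge University Press.

Rezakhanlou, F. (2001). Continuum limit for some growth models II. {\it Ann.
Probab.} {\bf 29}.

Rezakhanlou, F. (2002). Continuum limit for some growth models. {\it Stochastic
Process. Appl.} {\bf 101}.

Sepp\"al\"ainen, T. (2000). Strong law of large numbers for the interface in
ballistic deposition. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 36}.

Toninelli, F. L. (2018). $(2+1)$-dimensional interface dynamics: mixing time,
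hydrodynamic limit and anisotropic KPZ growth. {\it Proceedings of the ICM}, Rio
de Janeiro.

Zhang, X. (2018). Domino shuffling height process and its hydrodynamic limit.
arXiv preprint.

Ziliotto, B. (2017). Stochastic homogenization of nonconvex Hamilton--Jacobi
equations: a counterexample. {\it Comm. Pure Appl. Math.} {\bf 70}.

\endgroup
\end{document}
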